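\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{alg}{Algorithm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\vX}{\mathbf{X}}
\newcommand{\vA}{\mathbf{A}}
\newcommand{\vB}{\mathbf{B}}
\newcommand{\vG}{\mathbf{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\delta_{\mathrm{noise}}}
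\newcommand{\ds}{\delta_{\mathrm{samp}}}
\newcommand{\dd}{\delta_{\mathrm{dim}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Manifold clustering in high-dimensional noise]{Manifold clustering in high-dimensional noise:\\ the optimal separation for exact recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the separation at which clusters on smooth submanifolds can be recovered exactly from noisy data, at every noise level and in arbitrarily high ambient dimension. Suppose that $n$ points are drawn from a bounded number of $C^\beta$ submanifolds of $\bR^p$ of dimensions at most $q\le p-3$, and are observed in Gaussian noise of variance $\sigma^2$ per coordinate. We prove that the minimax separation is of order
\[
\sigma\sqrt{\log n}+\Big(\frac{\log n}{n}\Big)^{\beta/q}+\omega^{\beta/(4\beta+q)}+\omega^{1/4},
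\qquad \omega=\frac{\sigma^4p\log n}{n}.
\]
When the first term dominates, there is a sharp cutoff at $\sigma\sqrt{8\log n}$. The threshold is attained in polynomial time, without knowledge of the number of clusters. In particular, clusters at vanishing distance can be recovered even when the noise in each observed distance exceeds the diameter of the submanifolds. The algorithm builds nearly isometric local charts from coarse to fine scales. It also estimates all distances between the noiseless points, at the minimax rate whenever the noise terms exceed the spacing of the sample.
\end{abstract}
\maketitle

\section{Introduction}

This paper asks how far apart $K$ smooth submanifolds of $\bR^p$ must be for $n$ noisy observations of them to be clustered without a single mistake.

\subsection{Problem formulation}

Consider compact connected submanifolds $\cM_1,\dots,\cM_K$ of $\bR^p$, of class $C^\beta$ and of dimensions $q_k\le q$. Each $\cM_k$ carries a probability measure $\mu_k$ and a weight $\pi_k$. We observe i.i.d.\ vectors
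\begin{equation}\label{eq:model}
X_i=Y_i+\xi_i,\qquad i\in[n]=\{1,\dots,n\}.
\end{equation}
Here a hidden label $z_i$ equals $k$ with probability $\pi_k$, the latent point $Y_i$ is drawn from $\mu_{z_i}$, and $\xi_i\sim N(0,\Sigma)$ is independent of $(z_i,Y_i)$, with $\Sigma\preceq\sigma^2I_p$. \emph{Exact recovery} means finding the partition $G^*$ of $[n]$ into the sets $G^*_k=\{i:z_i=k\}$. We seek the smallest separation $\delta=\min_{k\ne l}\dist(\cM_k,\cM_l)$ at which this is possible, and an efficient method that works at that separation.

Chen and Yang \cite{CY-DKM} introduced diffusion $K$-means for this problem. For noiseless data they proved that its semidefinite programming (SDP) relaxation is exact once $\delta$ exceeds $(\log n/n)^{1/q}$ by a logarithmic factor. Manifold models are, however, mostly used when $p$ is large, and then a little noise in each coordinate changes the problem. For $\Sigma=\sigma^2I_p$, the vector $\xi_i$ has length about $\sigma\sqrt p$, and each squared distance $\|X_i-X_j\|^2$ has random fluctuations of order at least $\sigma^2\sqrt p$. When $\sigma^4p\gg\delta^4$, the entries of a similarity matrix no longer resolve the gap between clusters.

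If each $\cM_k$ is a single point, then \eqref{eq:model} is a Gaussian mixture and the answer is known. For a bounded number of clusters of equal size, exact recovery has a cutoff at
\begin{equation}\label{eq:gmm}
\delta^2=4\sigma^2\Big(1+\sqrt{1+\frac{Kp}{n\log n}}\Big)\log n,
\end{equation}
by results of Ndaoud \cite{Ndaoud} and of Chen and Yang \cite{CY-GMM}. This tolerates far more noise, because all points of a cluster share one mean and can be pooled. For manifolds, the direction that separates two clusters changes from place to place. It has to be learned from neighboring points, while the noise hides which points are neighbors.

\subsection{Our contributions}

Put $\omega=\sigma^4p\log n/n$ and define
\begin{equation}\label{eq:scales}
\dn=\sigma\sqrt{8\log n},\qquad
\ds=\Big(\frac{\log n}{n}\Big)^{\beta/q},\qquad
\dd=\max\big\{\omega^{\beta/(4\beta+q)},\,\omega^{1/4}\big\}.
\end{equation}
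We allow $p$ and $\sigma$ to depend on $n$ arbitrarily, and we prove the following.

\begin{enumerate}
\item A polynomial-time algorithm achieves exact recovery when $\delta\ge(1+\alpha)\dn+C(\ds+\dd)$, for any fixed $\alpha>0$ (Theorem~\ref{thm:upper}). The clusters may have different dimensions, and neither $K$ nor $\Sigma$ is needed.
\item Every estimator fails on some model, with probability tending to one, when $\delta$ is below any one of $(1-\alpha)\dn$, $c\,\ds$ and $c\,\dd$ (Theorem~\ref{thm:lower}). The two bounds match, including all logarithmic factors and the constant in $\dn$.
\item All latent distances $\|Y_i-Y_j\|$ can be estimated with uniform error $C(\dn+\ds+\dd)$ in $O(n^2p+n^3)$ operations (Theorem~\ref{thm:dist}). This rate is minimax once it exceeds a constant multiple of $(\log n/n)^{1/q}$ (Corollary~\ref{cor:dist}).
\end{enumerate}

The main new phenomenon is the term $\dd$. To attain it, we alternate between finding neighborhoods and estimating distances. If neighborhoods of radius $r$ are known, then suitably rescaled local principal components give an isometric copy of the latent points up to an error of order $r^\beta$. This error is much smaller than $r$, so neighborhoods of radius $r/2$ become known. The key estimate, Lemma~\ref{lem:pca}, needs no eigengap. It holds even when the estimated principal directions are almost orthogonal to the true ones.

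\subsection{Related work}

In fixed ambient dimension and with bounded noise, Arias-Castro \cite{AC} analyzed methods based on pairwise distances. The closest work on manifold clustering is that of Arias-Castro, Chen and Lerman \cite{ACL}. They showed that local linear fits separate noiseless $C^2$ surfaces at distance slightly above $(\log n/n)^{2/q}$, allowed for bounded noise, and discussed smoother surfaces. The term $\ds$, and the idea of beating the sample spacing by higher-order fits, go back to their paper. Our contribution concerns the other two terms. Intersecting manifolds are treated in \cite{ALZ,GHL}, and \cite{ChenLi} gives minimax rates for the eigenpairs of the associated Laplace operator. These papers do not determine the effect of a growing ambient dimension.

For Gaussian mixtures, the role of the quantity $\omega^{1/4}$ was identified in \cite{GV,Ndaoud,CY-GMM}; see also \cite{AFW}. With many components, there is evidence that efficient methods cannot reach the information-theoretic threshold \cite{EGV}. We compare with this in Remark~\ref{rem:exponent}.

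Kernel matrices and distances under high-dimensional noise are studied in \cite{ElKaroui,EKW,LandaCheng,LKL}. These analyses rely on the individual products $\langle\xi_i,\xi_j\rangle$ being small, which in our model means $\sigma^4p\to0$. Some of them allow heterogeneous noise, which we do not. Stronger noise is treated in \cite{PG,DingWu} for signals in a linear subspace of fixed dimension. The manifold fitting method of \cite{FILN} uses a sample size nearly linear in $p$. Distance denoising with independent errors for each pair of points, which is a different model, is studied in \cite{HJM}.

Several of our ingredients are known. The rescaled principal directions are a variant of the noise-reduction estimator of Yata and Aoshima \cite{YA}, and they undo the shrinkage of out-of-sample scores described by Lee, Zou and Wright \cite{LZW}. Multiscale local PCA appears in \cite{ACM}, and local polynomial fits of manifolds in \cite{AL}. We also use norming sets \cite{JSW} and a discrete Remez inequality in the spirit of \cite{Yomdin}. Exhibiting one label whose flip raises the posterior is a standard route to lower bounds for exact recovery \cite{ABH}.

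\subsection{Notation}

We write $\|\cdot\|$ for Euclidean and operator norms, $B(x,r)$ for closed balls, and $\cM=\bigcup_k\cM_k$. For an orthogonal projector $P$ we put $P^\perp=I-P$. Constants $c,C$ may change between occurrences and never depend on $n$, $p$, $\sigma$ or $\delta$. Running times count arithmetic operations, with cubic cost for an eigendecomposition.

Section~\ref{sec:prelim} defines the model class and states three deterministic lemmas. Section~\ref{sec:method} describes the algorithm, Section~\ref{sec:main} states the results, and Section~\ref{sec:proofs} proves them. The deterministic lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

Fix integers $q\ge1$ and $\beta\ge2$, and a number $\Lambda\ge1$. A constant is \emph{structural} if it depends only on $(q,\beta,\Lambda)$.

\subsection{Regular submanifolds}

\begin{defn}[Regularity]\label{def:regular}
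A compact connected $s$-dimensional submanifold $\cM'\subset\bR^p$ without boundary is \emph{regular} if every $y\in\cM'$ admits a map
\[
\Phi_y(u)=y+O_yu+F_y(u),\qquad u\in\bR^s,\quad \|u\|\le1/\Lambda,
\]
whose image lies in $\cM'$ and contains $\cM'\cap B(y,1/\Lambda)$. Here $O_y\in\bR^{p\times s}$ has orthonormal columns, and $F_y$ is a $C^\beta$ map with $O_y^\top F_y\equiv0$. The map $F_y$ and its first derivative vanish at $0$, and its derivatives of orders $2,\dots,\beta$ have operator norm at most $\Lambda$.
\end{defn}

Every compact connected $C^\beta$ submanifold without boundary is regular for some $\Lambda$. The definition does not restrict the dimension of its linear span.

Let $\Theta(\delta)$ be the class of models \eqref{eq:model} with the following properties. Each $\cM_k$ is regular, with $1\le q_k\le q$. Each $\mu_k$ has a density in $[1/\Lambda,\Lambda]$ with respect to volume, and $\pi_k\ge1/\Lambda$, so that $K\le\Lambda$. Finally, $\Sigma\preceq\sigma^2I_p$ and $\dist(\cM_k,\cM_l)\ge\delta$ for $k\neq l$. In $\Theta(0)$ the submanifolds may intersect.

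Let $\Psi_y$ be the Taylor polynomial of $\Phi_y$ at $0$ of degree $\beta-1$. Since $F_y$ is $1$-Lipschitz,
\begin{equation}\label{eq:chart}
\|u-u'\|\le\|\Phi_y(u)-\Phi_y(u')\|\le\sqrt2\,\|u-u'\|,\qquad \|\Phi_y(u)-\Psi_y(u)\|\le\Lambda\|u\|^\beta .
\end{equation}
Hence, with structural constants,
\begin{equation}\label{eq:mass}
\mu_k(B(x,t))\le Ct^{q_k}\quad(x\in\bR^p,\ t>0),\qquad \mu_k(B(y,t))\ge ct^{q_k}\quad(y\in\cM_k,\ t\le1).
\end{equation}
Comparing masses gives the \emph{packing bounds}. For $t\le\min(r,1)$, a $t$-separated subset of $\cM_k\cap B(x,r)$ has at most $C(r/t)^{q_k}$ points, and a $t$-separated subset of $\cM_k$ has at most $Ct^{-q_k}$ points.

\subsection{Polynomial sheets}

For $1\le s\le q$, let $\cC_s\subset\bR^s$ be the closed cube of side $1/\sqrt q$ centered at $0$. Its points have norm at most $1/2$. Divide it into $N_0^s$ equal closed \emph{grid cubes}, where $N_0$ is given by the next lemma.

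\begin{lem}[Discrete Remez inequality]\label{lem:remez}
There are a structural integer $N_0\ge6\sqrt q$ and a structural constant $C$ with the following property. If one point $u_\kappa$ is chosen in each of at least $N_0^s/\Lambda$ grid cubes $\kappa$, then $\sup_{\cC_s}|f|\le C\max_\kappa|f(u_\kappa)|$ for all real polynomials $f$ of degree at most $\beta^2$.
\end{lem}

As a consequence, a polynomial sheet that follows the union $\cM$ must follow a single component.

\begin{lem}[Rigidity of sheets]\label{lem:rigid}
Let $h\le1/(10\Lambda)$ and $t\ge h^\beta$. Let $\Gamma:\cC_s\to\bR^p$ be a polynomial map of degree at most $\beta-1$ whose image has diameter at most $4h$. Suppose that every grid cube contains a point $u$ with $\dist(\Gamma(u),\cM)\le t$. Then there is a $k$ such that $\dist(\Gamma(u),\cM_k)\le Ct$ for all $u\in\cC_s$, with $C$ structural.
\end{lem}

\subsection{Rescaled principal components}

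Fix an integer $D\le p$. Let $\vX$ be a matrix with $p$ columns and more than $D$ rows. Let $\nu$ be the smallest eigenvalue of $\vX\vX^\top$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\vX\vX^\top-\nu I$, with orthonormal eigenvectors $e_1,e_2,\dots$. For $\tau>0$, define $W=W(\vX,\tau)\in\bR^{D\times p}$ by
\begin{equation}\label{eq:W}
\text{row $j$ of }W=\begin{cases}\lambda_j^{-1/2}\,e_j^\top\vX&\text{if }\lambda_j>\tau,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
If $\vX$ has at most $D$ rows, set $W=0$. Ordinary PCA would use the factor $(\lambda_j+\nu)^{-1/2}$. In high dimension $\nu$ can be much larger than $\lambda_j$, so $W$ is far from a projection.

\begin{lem}[Approximate isometry]\label{lem:pca}
Let $P$ be the orthogonal projector onto a $D$-dimensional subspace $V\subset\bR^p$, and let $\vX$ have more than $D$ rows. Suppose that $\zeta:=\|\vX P^\perp\vX^\top-\nu_0I\|\le\tau/2$ for some $\nu_0\ge0$. Then
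\begin{equation}\label{eq:Wnorm}
\|W\|^2\le1+(\nu_0+\zeta)/\tau,\qquad \|Wx\|\le\tau^{-1/2}\|\vX x\|\quad(x\in\bR^p).
\end{equation}
Moreover, there is $U\in\bR^{p\times D}$ with orthonormal columns such that, for all $y\in V$ and all weight vectors $w$,
\begin{equation}\label{eq:iso}
\|UWy-y\|\le\sqrt{8\tau}\,\|w\|+\|y-P\vX^\top w\|.
\end{equation}
\end{lem}

Thus $W$ is nearly isometric on the vectors that can be approximated by a combination of the rows of $\vX$ with small weights.

\section{Coarse-to-fine clustering}\label{sec:method}

Fix $\alpha\in(0,1]$. The method uses constants $\eta,A,r_*,\gamma,B_0,c_0,C_2,D_0$ that depend only on $(q,\beta,\Lambda,\alpha)$ and are specified in Section~\ref{sec:constants}. Put $D=\min(p,D_0)$ and
\begin{equation}\label{eq:tuning}
\eps=\eta\,\sigma\sqrt{\log n}+A(\ds+\dd),\qquad h=\min\{\eps^{1/\beta},r_*\},\qquad m=\frac{nh^q}{20q}.
\end{equation}
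These are the target accuracy, the finest radius and the local sample size. Let $L\ge0$ be the integer with $2^Lh\in(r_*/2,r_*]$. For $0\le\ell\le L$ put
\[
r_\ell=2^{L-\ell}h,\qquad \eps_\ell=\max\{\eps,r_\ell^\beta\},
\]
and put $r_{L+1}=h$. Note that $\eps_L=\eps$, and that $\eps_\ell=r_\ell^\beta$ for $\ell<L$.

\subsection{Local charts and distances}

Split $[n]$ into three folds whose sizes differ by at most one. The procedure is run once for each fold. Within the chosen fold, fix disjoint sets $I_{\ell,s}$ of size $\lceil mr_\ell^{-s}\rceil$, for $0\le\ell\le L+1$ and $1\le s\le q$. They fit for large $n$, since their total size is at most $6qmh^{-q}=0.3n$. Let $I_\ell=\bigcup_sI_{\ell,s}$, and let $T_\ell=[n]\setminus(I_0\cup\dots\cup I_\ell)$ be the set of indices still unused after level $\ell$.

Given a dissimilarity $d$, to \emph{thin $I_\ell$ by $d$} means to keep, for each $s$, those $j\in I_{\ell,s}$ with
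\[
\#\{j'\in I_{\ell,s}:d(j,j')\le2\gamma r_\ell\}\le B_0m .
\]
Thinning prevents a cluster of low dimension from outnumbering a nearby cluster of higher dimension.

\begin{alg}[Local charts]\label{alg:charts}
Set $d_{-1}\equiv0$. For $\ell=0,\dots,L$, with $r=r_\ell$ and $d=d_{\ell-1}$, do the following.
\begin{enumerate}[1.]
\item Thin $I_\ell$ by $d$, obtaining $I_\ell^\circ$.
\item Greedily choose a maximal set of \emph{anchors} in $I_\ell$ with pairwise dissimilarities $d(a,b)>r$.
\item For each anchor $a$, form the training set $\cS_a=\{j\in I^\circ_\ell:d(a,j)\le5r\}$ and the cell $\cN_a=\{i\in T_\ell:d(a,i)\le3r\}$.
\item For anchors $a,b$, possibly equal, let $W_{ab}$ be the matrix \eqref{eq:W} computed from the rows $X_j$, $j\in\cS_a\cup\cS_b$, with $\tau=m\eps_\ell^2$.
\item For $i\in T_\ell$, let $a(i)$ be the first anchor minimizing $d(a,i)$. For $i,j\in T_\ell$, set
\[
d_\ell(i,j)=\|W_{a(i)a(j)}(X_i-X_j)\|.
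\]
\end{enumerate}
\end{alg}

Every pair $i,j$ avoids at least one fold. We define $\hat d_{ij}$ to be $d_L(i,j)$ from the run on the first such fold.

\subsection{The sheet graph}

When $\eps$ is smaller than the spacing of the sample, the nearest neighbors of a point may belong to another cluster. We therefore link points that lie near a common polynomial sheet.

For $1\le s\le q$, fix a finite set $\cQ_s$ of polynomial maps $\cC_s\to\bR^D$ of degree at most $\beta-1$ and supremum norm at most $2h$. We require every polynomial map of that degree and norm at most $h$ to be within $h^\beta$ of a member of $\cQ_s$. A grid of mesh $ch^\beta$ on the coefficients gives such a set with $h^{-O(1)}=n^{O(1)}$ elements. Put
\[
\rho_0=(1+\alpha/2)\,\sigma\sqrt{2\log n}+2\eps,\qquad \rho=\rho_0+C_2\eps .
\]

\begin{alg}[Sheet graph]\label{alg:graph}
Start from the empty graph on $[n]$. In each of the three runs, thin $I_{L+1}$ by $d_{L-1}$, obtaining $I_{L+1}^\circ$. Then do the following for each anchor $a$ of level $L$.
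\begin{enumerate}[1.]
\item Compute the scores $x_i=W_{aa}X_i$ for $i\in\cN_a$. Call the elements of $\Omega_a=\cN_a\cap I^\circ_{L+1}$ \emph{witnesses}.
\item Consider all sheets $\Gamma=x_j+Q$ with $j\in\Omega_a$ and $Q\in\cQ_1\cup\dots\cup\cQ_q$. \emph{Accept} $\Gamma$ if, for every grid cube $\kappa$, at least $c_0m/2$ witnesses $i\in\Omega_a$ satisfy $\dist(x_i,\Gamma(\kappa))\le C_2\eps$.
\item Join distinct $i,i'\in\cN_a$ if $x_i$ and $x_{i'}$ are within $\rho$ of the image of the same accepted sheet.
\end{enumerate}
Return the partition $\hat G$ of $[n]$ into connected components.
\end{alg}

Both algorithms use the data only through the inner products $\langle X_i,X_j\rangle$. Each distance test in Algorithm~\ref{alg:graph} is a semialgebraic condition of bounded size. The total cost is therefore $O(n^2p)+n^{O(1)}$.

\subsection{Diffusion $K$-means on the sheet graph}

The graph can also serve as the input of the SDP in \cite{CY-DKM}. Let $\mathcal L$ be its Laplacian. The kernel matrix $\mathcal K=I-\mathcal L/n$ is symmetric, stochastic and positive semidefinite. For this kernel and diffusion time $t$, the relaxed diffusion $K$-means is
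\begin{equation}\label{eq:sdp}
\max\big\{\tr(\mathcal K^{2t}Z):\ Z=Z^\top\succeq0,\ \tr Z=K,\ Z\mathbf 1=\mathbf 1,\ Z\ge0\text{ entrywise}\big\}.
\end{equation}
Its target is the orthogonal projector $Z^*$ onto the span of the indicator vectors of the sets $G_k^*$.

\section{Main results}\label{sec:main}

\subsection{The threshold for exact recovery}

\begin{thm}[Exact recovery in polynomial time]\label{thm:upper}
Let $\alpha\in(0,1]$. There are $C$ and $n_0$, depending only on $(q,\beta,\Lambda,\alpha)$, such that the following holds for all $n\ge n_0$, all $p$ and all $\sigma\ge0$. If
\begin{equation}\label{eq:sep}
\delta\ge(1+\alpha)\,\dn+C(\ds+\dd),
\end{equation}
then $\Prob(\hat G=G^*)\ge1-Cn^{-\alpha/4}$ under every model in $\Theta(\delta)$. With the same probability, $Z^*$ is the unique solution of \eqref{eq:sdp} for every integer $t\ge1$.
\end{thm}

\begin{thm}[Information-theoretic lower bound]\label{thm:lower}
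There are $\Lambda_0$ and $c>0$, depending only on $(q,\beta)$, with the following property. Fix $\Lambda\ge\Lambda_0$ and $\alpha\in(0,1)$. Let $p\ge q+3$, $\sigma\ge0$ and $\delta$ depend arbitrarily on $n$. If
\[
\delta\le\max\{(1-\alpha)\dn,\ c\,\ds,\ c\,\dd\},
\]
then
\[
\lim_{n\to\infty}\ \inf_{\tilde G}\ \sup_{\Theta(\delta)}\ \Prob(\tilde G\ne G^*)=1,
\]
where the infimum is over all estimators. This remains true if it is known that $K=2$, $q_1=q_2=q$ and $\Sigma=\sigma^2I_p$.
\end{thm}

Together, the theorems show that the minimax separation is of order $\dn+\ds+\dd$. If $\ds+\dd=o(\dn)$, the minimax error probability drops from one to zero at $\delta=(1+o(1))\,\sigma\sqrt{8\log n}$. In that regime, not knowing the submanifolds costs nothing to first order.

\begin{rem}[How much noise can be tolerated]
The minimax separation tends to zero if and only if $\sigma^2\log n\to0$ and $\sigma^4p=o(n/\log n)$. Accuracy of the individual observed inner products requires $\sigma^4p=o(1)$, so the admissible ambient dimension is larger by a factor $n/\log n$.

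For example, let $q=\beta=2$, $p=n$ and $\sigma=n^{-1/4}$. The noise vectors have length about $n^{1/4}$, and the observed inner products have errors of order one. The minimax separation is nevertheless of order $(\log n/n)^{1/5}$. It also tends to zero for $p=n^2$ and $\sigma=n^{-1/3}$. In that case one cannot even estimate a translation of a known submanifold, since $\sigma^2p/n\to\infty$.
\end{rem}

\begin{rem}[Interpretation of the exponent]\label{rem:exponent}
The following is a heuristic reading of the theorems. Two $C^\beta$ submanifolds at distance $\delta$ can turn their separating direction through a right angle within a patch of radius $\delta^{1/\beta}$. They thus behave like a Gaussian mixture with $K_{\rm eff}=\delta^{-q/\beta}$ components. Substituting $K_{\rm eff}$ for $K$ in \eqref{eq:gmm} gives $\delta^{4+q/\beta}\asymp\omega$ in high dimension.

For mixtures with arbitrary centers and $p\ge n$, the low-degree bounds of \cite{EGV} suggest that efficient methods pay $K^2$ in place of $K$, as long as $K^2\le n$. The same substitution would then give the worse exponent $\beta/(4\beta+2q)$. Theorem~\ref{thm:upper} shows that no such loss occurs on manifolds, where the patches can be located one scale at a time.
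\end{rem}

\subsection{Recovery of the latent distances}

The next result needs no separation, and it applies in particular to a single submanifold. We run Algorithm~\ref{alg:charts} with $\alpha=1$.

\begin{thm}[Uniform estimation of distances]\label{thm:dist}
There are structural constants $C$ and $n_0$ such that, for all $n\ge n_0$, all $p$ and $\sigma$, and every model in $\Theta(0)$, with probability at least $1-n^{-1}$,
\[
\max_{i,j\in[n]}\big|\hat d_{ij}-\|Y_i-Y_j\|\big|\le C(\dn+\ds+\dd).
\]
On the same event, $\hat d$ is computed in $O(n^2p+n^3)$ operations.
\end{thm}

\begin{cor}[Optimality of the distance estimates]\label{cor:dist}
Let $\Lambda\ge\Lambda_0$ and $p\ge q+3$. There are structural constants $c,C>0$ such that, if $\dn+\dd\ge C(\log n/n)^{1/q}$, then
\[
\lim_{n\to\infty}\ \inf_{\tilde d}\ \sup_{\Theta(0)}\ \Prob\Big(\max_{i,j}\big|\tilde d_{ij}-\|Y_i-Y_j\|\big|>c(\dn+\ds+\dd)\Big)=1 .
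\]
\end{cor}

\begin{rem}[Computation and scope]
In the regime of Corollary~\ref{cor:dist}, its proof shows that the graph with edges $\{\hat d_{ij}\le\delta/2\}$ already gives exact recovery at the optimal order of $\delta$. The search over sheets, whose polynomial degree is large, is needed only below the sample spacing and for the sharp constant. The method takes $(q,\beta,\Lambda)$ and the bound $\sigma$ as input, and we have not optimized $C$ or $n_0$. We do not obtain sharp constants for $\ds$ and $\dd$, and we do not treat a growing number of clusters.
\end{rem}

\section{Proofs}\label{sec:proofs}

We use three standard inequalities \cite{LM,Vershynin}. Let $g\sim N(0,\Sigma')$ in $\bR^d$ with $\Sigma'\preceq\varsigma^2I$, and let $\Xi'$ have $k$ independent rows distributed as $g$. For $x>0$,
\begin{align}
\Prob\big(\|g\|>\varsigma(\sqrt d+\sqrt{2x})\big)&\le e^{-x},\label{eq:g1}\\
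\Prob\big(\big|\|g\|^2-\tr\Sigma'\big|>2\varsigma^2(\sqrt{dx}+x)\big)&\le2e^{-x},\label{eq:g2}\\
\Prob\big(\|\Xi'\|>\varsigma(\sqrt k+\sqrt d+\sqrt{2x})\big)&\le e^{-x}.\label{eq:g3}
\end{align}

\subsection{Choice of constants}\label{sec:constants}

Lemma~\ref{lem:latent} below provides structural constants $\gamma,c_0,C_0,A_0$. Set $C_1=5C_0+2$ and $C_2=2C_1+\Lambda+3$. Let $C_3$ be $C_1+C_2+1$ times the constant of Lemma~\ref{lem:rigid}, and let $C_4=C_1+C_2+C_3+4$. These constants are all structural. Next put
\[
\eta=\frac{\alpha}{C_4},\qquad C_*=2C_1+8+\frac{16}{\eta},\qquad r_*=\min\Big\{\frac1{10\Lambda},\frac{\gamma}{2C_*}\Big\},\qquad B_0=2\Big(\frac2{r_*}\Big)^q .
\]
The constant $D_0$ is then given by Lemma~\ref{lem:train}. Finally, observe that
\[
m\eps^4=\frac{n}{20q}\min\{\eps^{4+q/\beta},\,r_*^q\eps^4\}.
\]
We can therefore choose $A$ so large that, for $n\ge n_0$,
\begin{equation}\label{eq:basic}
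m\ge A_0\log n,\qquad \sigma^4p\log n\le m\eps^4,\qquad \sigma\sqrt{\log n}\le\eps/\eta .
\end{equation}
We enlarge $n_0$ when needed. Unless stated otherwise, we consider one of the three runs.

\subsection{Proof of Theorem~\ref{thm:dist}}\label{sec:proofdist}

We keep $\alpha\in(0,1]$ general for later use. The training sets are selected using the noisy data, so their noise vectors are not independent Gaussians. We handle this by enclosing each training set in a set of comparable size that depends only on the latent variables.

Let $j\in I_{\ell,s}$, where $0\le\ell\le L+1$.
\begin{itemize}
\item Call $j$ \emph{clear} if $q_{z_j}=s$ and $\dist(Y_j,\cM_k)>3\gamma r_\ell$ for all $k$ with $q_k<s$.
\item Call $j$ \emph{light} if at most $B_0m$ indices $j'\in I_{\ell,s}$ satisfy $\|Y_j-Y_{j'}\|\le\gamma r_\ell$.
\end{itemize}
For $a\in I_\ell$, define the region $\cR_a=\cM\cap B(Y_a,6r_\ell)$ if $1\le\ell\le L$, and $\cR_a=\cM$ if $\ell=0$. Let $\bar\cS_a$ be the set of light $j\in I_\ell$ with $Y_j\in\cR_a$. For $a\in I_L$, let $\bar\Omega_a$ be the set of light $j\in I_{L+1}$ with $Y_j\in\cR_a$. Then
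\begin{equation}\label{eq:size}
|\bar\cS_a|\le C'm,\qquad|\bar\Omega_a|\le C'm,
\end{equation}
where $C'\ge1$ is a structural multiple of $B_0$. Indeed, for $\ell\ge1$ the region is covered by $C\gamma^{-q}$ sets of diameter at most $\gamma r_\ell$, and each of them contains at most $B_0m$ light points for each $s$. For $\ell=0$, the whole batch has at most $qB_0m$ elements.

The next three lemmas are proved in Sections~\ref{sec:latent}--\ref{sec:test}.

\begin{lem}[Latent sample]\label{lem:latent}
There are positive structural constants $\gamma\le1/(24q)$, $c_0$, $C_0$ and $A_0\ge6$ with the following property. If $m\ge A_0\log n$ and $r_*\le1/(10\Lambda)$, then with probability at least $1-n^{-2}$ the statements below hold for all $0\le\ell\le L+1$, all $k$ and all $y\in\cM_k$, with $r=r_\ell$.
\begin{enumerate}[(a)]
\item At least $c_0m$ indices $j\in I_{\ell,q_k}$ have $z_j=k$ and $\|Y_j-y\|\le\gamma r$.
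\item If $j\in I_{\ell,s}$ is clear, then at most $2m$ indices $j'\in I_{\ell,s}$ have $\|Y_j-Y_{j'}\|\le3\gamma r$.
\item For each grid cube $\kappa\subset\cC_{q_k}$, at least $c_0m$ clear $j\in I_\ell$ have $z_j=k$ and $Y_j=\Phi_y(ru)$ with $u$ in the interior of $\kappa$. These points lie in $B(y,r/\sqrt2)$.
\item There are weights $w_j$, supported on the clear $j\in I_\ell$ with $\|Y_j-y\|\le r$, such that $\|w\|\le C_0/\sqrt m$ and $\|y-\sum_jw_jY_j\|\le C_0r^\beta$.
\end{enumerate}
\end{lem}

\begin{lem}[Noise in the training sets]\label{lem:train}
For a suitable $D_0$, the following holds with probability at least $1-n^{-2}$, for all $\ell\le L$ and $a,b\in I_\ell$. Let $\vX$ and $\Xi$ have rows $X_j$ and $\xi_j$, $j\in\bar\cS_a\cup\bar\cS_b$, and let $\tau=m\eps_\ell^2$. There are an orthogonal projector $P$ of rank $D$ and a number $\nu_0\in[0,\sigma^2p]$ such that
\begin{gather}
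\|\vX P^\perp\vX^\top-\nu_0I\|\le\alpha\tau/4,\qquad\|\Xi P\|\le\sqrt\tau,\label{eq:train1}\\
\|P^\perp Y_i\|\le\eps_\ell,\qquad\|\vX P^\perp Y_i\|\le\sqrt\tau\,\eps_\ell\qquad\text{whenever }Y_i\in\cR_a\cup\cR_b.\label{eq:train2}
\end{gather}
\end{lem}

\begin{lem}[Noise in the unused points]\label{lem:test}
(a) With probability at least $1-n^{-2}$, we have $\|W_{ab}\xi_i\|\le4\sigma\|W_{ab}\|\sqrt{\log n}$ for all $\ell\le L$, all anchors $a,b$ of level $\ell$, and all $i\in T_\ell$.

(b) The following holds outside an event of probability $Cn^{-\alpha/4}$. If the latent points of the anchors of level $L$ are $h/2$-separated, then every such anchor $a$ satisfies
\begin{gather*}
\|W_{aa}\xi_i\|\le(1+\alpha/4)\,\sigma\|W_{aa}\|\sqrt{2\log n}\qquad\text{for all $i\in T_L$ with }Y_i\in\cR_a,\\
\#\big\{j\in\bar\Omega_a:\|W_{aa}\xi_j\|>\sigma\|W_{aa}\|(\log n)^{1/4}\big\}<c_0m/2 .
\end{gather*}
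\end{lem}

Work on the events of Lemmas~\ref{lem:latent}, \ref{lem:train} and \ref{lem:test}(a). We prove the following statements by induction on $\ell\le L$, with $r=r_\ell$.
\begin{enumerate}[(P1)]
\item The latent points of the anchors are $r/2$-separated. For each $y\in\cM$, some cell contains all $i\in T_\ell$ with $\|Y_i-y\|\le r$.
\item Thinning of $I_\ell$ keeps all clear indices, and keeps only light ones. If $\ell=L$, the same holds for $I_{L+1}$.
\item We have $\cS_a\subset\bar\cS_a$. If $i\in\cN_a$, then $Y_i\in\cR_a$, and $\cS_a$ contains all clear $j\in I_\ell$ with $\|Y_j-Y_i\|\le r$.
\item If $\cN_a\cup\cN_b\ne\emptyset$, there is $U_{ab}\in\bR^{p\times D}$ with orthonormal columns such that
\[
\max_{i\in\cN_a\cup\cN_b}\|U_{ab}W_{ab}Y_i-Y_i\|\le C_1\eps_\ell,\qquad \sigma\|W_{ab}\|\le\Big(1+\frac\alpha8\Big)\sigma+\frac{\eps}{\sqrt{\log n}} .
\]
\item For all $i,j\in T_\ell$, we have $\big|d_\ell(i,j)-\|Y_i-Y_j\|\big|\le C_*\eps_\ell$.
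\end{enumerate}

\smallskip\noindent{\bf Neighborhoods: (P1)--(P3).}
Let $\ell=0$. There is a single anchor, and its cell is $T_0$. Each $I_{0,s}$ has at most $B_0m$ elements, so all of them are light and are kept. The same is true of $I_{1,s}$ if $L=0$. The training set is $I_0$, and (P1)--(P3) follow.

Let $\ell\ge1$. By (P5) at level $\ell-1$, the error of $d=d_{\ell-1}$ on $T_{\ell-1}=I_\ell\cup T_\ell$ is at most
\[
C_*(2r)^\beta\le2C_*r_*r\le\gamma r .
\]
So a latent distance of at most $\gamma r$ implies $d\le2\gamma r$, which in turn implies a latent distance of at most $3\gamma r$. With Lemma~\ref{lem:latent}(b), this gives (P2).

The latent points of the anchors are $(1-\gamma)r$-separated. By Lemma~\ref{lem:latent}(a) and maximality, each $y\in\cM$ is within $(1+2\gamma)r$ of $Y_a$ for some anchor $a$. If $\|Y_i-y\|\le r$, then $d(a,i)\le(2+3\gamma)r\le3r$. This gives (P1).

Every index in $\cS_a\cup\cN_a$ has its latent point within $(5+\gamma)r$ of $Y_a$. If $i\in\cN_a$ and $\|Y_j-Y_i\|\le r$, then $d(a,j)\le(4+2\gamma)r\le5r$. With (P2), this gives (P3).

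\smallskip\noindent{\bf Charts: (P4).}
The bounds \eqref{eq:train1} and \eqref{eq:train2} survive the deletion of any set of rows. By (P3), they hold for the matrices $\vX,\Xi$ indexed by $\cS_a\cup\cS_b$. These have at least $c_0m>D$ rows, by (P3) and Lemma~\ref{lem:latent}(c). So Lemma~\ref{lem:pca} applies to $W=W_{ab}$ and gives a matrix $U=U_{ab}$.

Let $i\in\cN_a\cup\cN_b$, and take the weights $w$ of Lemma~\ref{lem:latent}(d) for $y=Y_i$. They are supported in $\cS_a\cup\cS_b$ by (P3), and
\[
\|PY_i-P\vX^\top w\|\le C_0r^\beta+\|\Xi P\|\,\|w\|\le2C_0\eps_\ell .
\]
By \eqref{eq:iso}, $\|UWPY_i-PY_i\|\le(\sqrt8+2)C_0\eps_\ell\le5C_0\eps_\ell$. By \eqref{eq:Wnorm} and \eqref{eq:train2}, both $\|WP^\perp Y_i\|$ and $\|P^\perp Y_i\|$ are at most $\eps_\ell$. Adding these three bounds gives the first part of (P4). The second part follows from \eqref{eq:Wnorm} and \eqref{eq:basic}, since
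\[
\sigma^2\|W\|^2\le\Big(1+\frac\alpha4\Big)\sigma^2+\frac{\sigma^4p}{m\eps^2}\le\Big(1+\frac\alpha4\Big)\sigma^2+\frac{\eps^2}{\log n}.
\]

\smallskip\noindent{\bf Distances: (P5).}
By (P1), every $i\in T_\ell$ lies in $\cN_{a(i)}$. By (P4), Lemma~\ref{lem:test}(a) and \eqref{eq:basic},
\[
\big|d_\ell(i,j)-\|Y_i-Y_j\|\big|\le2C_1\eps_\ell+8\big(2\sigma\sqrt{\log n}+\eps\big)\le C_*\eps_\ell .
\]
This completes the induction. Statement (P5) at level $L$ and a union bound over the three runs give the error bound of the theorem.

The Gram matrix costs $O(n^2p)$. By (P1) and \eqref{eq:size}, level $\ell$ has $O(r_\ell^{-q})$ anchors, with training sets of size $O(m)$. All eigendecompositions together cost $O(h^{-2q}m^3)=O(n^3)$. The remaining work is $O(n^2)$ at each of $O(\log n)$ levels. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

We work on the events used above and on that of Lemma~\ref{lem:test}(b). Fix an anchor $a$ of level $L$ with a nonempty cell, and write $W=W_{aa}$ and $U=U_{aa}$. By (P1), (P3) and (P4), every $i\in\cN_a$ satisfies
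\begin{equation}\label{eq:scores}
\|Ux_i-Y_i\|\le C_1\eps+\|W\xi_i\|,\qquad \|W\xi_i\|\le\rho_0 .
\end{equation}
Here we used $(1+\alpha/4)(1+\alpha/8)\le1+\alpha/2$. Call a witness $j$ \emph{quiet} if $\|W\xi_j\|\le\eps$. For large $n$,
\[
\sigma\|W\|(\log n)^{1/4}\le(2/\eta+1)\,\eps\,(\log n)^{-1/4}\le\eps .
\]
Also $\Omega_a\subset\bar\Omega_a$ by (P2) and (P3). Hence fewer than $c_0m/2$ elements of $\Omega_a$ fail to be quiet.

\smallskip\noindent{\bf No edge joins two clusters.}
Let $\Gamma$ be an accepted sheet. For each grid cube, at least one of the witnesses counted in the acceptance rule is quiet. By \eqref{eq:scores}, each grid cube thus contains a point $u$ with
\[
\dist(U\Gamma(u),\cM)\le(C_1+C_2+1)\eps .
\]
Since $h^\beta\le\eps$, Lemma~\ref{lem:rigid} gives a $k$ such that the whole image of $U\Gamma$ is within $C_3\eps$ of $\cM_k$. If $i\in\cN_a$ and $x_i$ is within $\rho$ of the image of $\Gamma$, then
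\begin{align*}
\dist(Y_i,\cM_k)&\le C_1\eps+\rho_0+\rho+C_3\eps=(1+\alpha/2)\dn+C_4\eps\\
&\le(1+\alpha)\dn+C_4A(\ds+\dd).
\end{align*}
This is less than $\delta$ if $C>C_4A$ in \eqref{eq:sep}. So all indices linked through $\Gamma$ have label $k$.

\smallskip\noindent{\bf Nearby points of one cluster are joined.}
Let $i,i'\in T_L$ have label $k$, with $\|Y_i-Y_{i'}\|\le h/(4\sqrt q)$. By (P1), choose $a$ such that $\cN_a$ contains all $l\in T_L$ with $\|Y_l-Y_i\|\le h$. Apply Lemma~\ref{lem:latent}(c) to $I_{L+1}$, with $y=Y_i$ and a grid cube containing $0$. By (P2), it yields at least $c_0m$ witnesses. One of them, say $j$, is quiet. It satisfies $z_j=k$ and
\[
\|Y_j-Y_i\|\le\sqrt2\,h/N_0\le h/(4\sqrt q).
\]
Let $\Phi$ and $\Psi$ be the parametrization of $\cM_k$ at $Y_j$ and its Taylor polynomial. By \eqref{eq:chart}, the set $\Phi(h\,\cC_{q_k})$ contains $Y_i$ and $Y_{i'}$, and it lies in $B(Y_i,h)$.

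The polynomial $u\mapsto U^\top(\Psi(hu)-Y_j)$ has norm at most $h/\sqrt2+\Lambda h^\beta\le h$ on $\cC_{q_k}$. Choose $Q\in\cQ_{q_k}$ within $h^\beta$ of it, and put $\Gamma=x_j+Q$. Suppose that $l\in T_L$ and $Y_l=\Phi(hu)$ with $u\in\cC_{q_k}$. Then $l\in\cN_a$, and \eqref{eq:scores} gives
\begin{align*}
\|x_l-\Gamma(u)\|&\le\|x_l-U^\top Y_l\|+\|x_j-U^\top Y_j\|+(\Lambda+1)h^\beta\\
&\le\|W\xi_l\|+(C_2-1)\eps .
\end{align*}
By Lemma~\ref{lem:latent}(c) with $y=Y_j$, each grid cube contains the parameters $u$ of more than $c_0m/2$ quiet witnesses. So $\Gamma$ is accepted. The same display shows that $x_i$ and $x_{i'}$ are within $\rho$ of its image, so $i$ and $i'$ are joined.

\smallskip\noindent{\bf Connected components.}
Suppose that a finite set $F\subset\cM_k$ is $t$-dense in $\cM_k$. Then the graph joining points of $F$ at distance at most $2t$ is connected. Otherwise, the closed $t$-neighborhoods of one component and of its complement in $F$ would disconnect $\cM_k$.

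By Lemma~\ref{lem:latent}(a) for $I_{L+1}\subset T_L$, the latent points indexed by $G_k^*\cap T_L$ are $\gamma h$-dense in $\cM_k$. Since $2\gamma\le1/(4\sqrt q)$, the set $G_k^*\cap T_L$ is nonempty and connected in the sheet graph. Any two indices lie in $T_L$ for a common run. A union bound over the runs gives $\hat G=G^*$ with the stated probability.

\smallskip\noindent{\bf The semidefinite program.}
On this event $0\preceq\mathcal K^{2t}\preceq I$, and the eigenspace of $\mathcal K^{2t}$ for the eigenvalue $1$ is the range of $Z^*$. A feasible $Z$ is stochastic and positive semidefinite, so $0\preceq Z\preceq I$. We have $\tr(\mathcal K^{2t}Z)\le\tr Z=K$, with equality if and only if the range of $Z$ lies in that of $Z^*$. In that case $Z\preceq Z^*$, and equality of the traces forces $Z=Z^*$. Since $Z^*$ is feasible, it is the unique solution. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

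The notation of the algorithm is not used here, and constants depend only on $(q,\beta)$. We may assume that $\alpha\le1/2$. The classes $\Theta(\delta)$ decrease in $\delta$, so it suffices to treat
\[
\delta=\max\{(1-\alpha)\dn,\ c_1\ds,\ c_2\dd\}
\]
for small constants $c_1,c_2$. By passing to subsequences, we may assume that the same term attains the maximum for all $n$.

We take $\Sigma=\sigma^2I_p$ and two clusters, with uniform labels $z_i\in\{\pm1\}$. An estimator of $G^*$ gives, by a random choice of sign, an estimator of $z=(z_i)$ with at least half its success probability. It is therefore enough to find a prior on $\Theta(\delta)$ under which every estimator of $z$ succeeds with probability $o(1)$.

Let $u_1,\dots,u_n$ be uniform on the unit sphere $\bS^q\subset\bR^{q+1}$. We reveal them to the estimator, and we set
\[
Y_i=(u_i,\ z_i\psi(u_i)),\qquad \cM_\pm=\{(u,\pm\psi(u)):u\in\bS^q\}.
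\]
Here $\psi:\bR^{q+1}\to\bR^{p-q-1}$ is smooth, and its derivatives of orders $1,\dots,\beta$ have norm at most $1$.

These submanifolds and their sampling densities satisfy our assumptions with some $\Lambda_0=\Lambda_0(q,\beta)$. To see this, compose $u\mapsto(u,\pm\psi(u))$ with a standard graph chart of the sphere. The resulting parametrization has bounded derivatives up to order $\beta$, and its differential has singular values in $[1,C]$. This bounds the density above and below. Projection onto the tangent space at $y$ gives a map between $q$-dimensional spaces, and the inverse function theorem yields $\Phi_y$ on a ball of fixed radius. Its image covers a ball of fixed radius in $\cM_\pm$, because nearby points of $\cM_\pm$ have nearby base points. None of these bounds involves $p$.

\smallskip\noindent{\bf Case 1: $\delta=(1-\alpha)\dn$.}
Take $\psi$ constant, of norm $\delta/2$. The optimal estimator of $z$ takes the sign of the component of each $X_i$ along $\psi$. Its errors are independent, and each has probability
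\[
\Prob\big(N(0,1)>(1-\alpha)\sqrt{2\log n}\big)=n^{-(1-\alpha)^2+o(1)}.
\]
So the probability of making no error tends to zero.

\smallskip\noindent{\bf The prior for the other two cases.}
Let $p'=p-q-2$, so that $p'\ge p/(q+3)$. Fix a smooth $\phi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $h=(C_5\delta)^{1/\beta}$ for a large constant $C_5$.

If $h\le1/10$, take a maximal $5h$-separated set $o_1,\dots,o_J$ in $\bS^q$, and put $\phi_j(u)=\phi(\|u-o_j\|/h)$. Otherwise, reset $h=1$ and take $J=1$ and $\phi_1\equiv1$. Call $\{\phi_j>0\}$ a \emph{patch} and $\{\phi_j=1\}$ its \emph{core}. In both situations the patches are disjoint, each patch and each core has probability of order $h^q$, and
\[
J\asymp h^{-q},\qquad h^q\asymp\min\{\delta^{q/\beta},1\}.
\]
Draw $v_1,\dots,v_J$ independently and uniformly from the unit sphere of $\bR^{p'}$, and set
\[
\psi(u)=\delta\Big(1-\sum_j\phi_j(u),\ \sum_j\phi_j(u)v_j\Big)\in\bR\times\bR^{p'} .
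\]
For large $C_5$ the derivative bounds hold. Also $\|\psi\|\ge\delta/\sqrt2$ everywhere. Since $\psi$ is $1$-Lipschitz, points of $\cM_+$ and $\cM_-$ whose base points are at distance $t$ have squared distance at least $t^2+(\sqrt2\delta-t)_+^2\ge\delta^2$. So the prior is supported on $\Theta(\delta)$.

\smallskip\noindent{\bf Case 2: $\delta=c_1\ds$.}
Choose $c_1$ so small that each patch has probability at most $\log n/(5n)$. Let $H$ count the patches that contain exactly one $u_i$, this point being in the core. For large $n$ we have $\E H\ge cJnh^qn^{-1/4}\ge c'n^{3/4}$. Changing one $u_i$ changes $H$ by at most $2$, so $\Var H\le Cn$ by the Efron--Stein inequality. Hence $H\to\infty$ in probability.

For such a point $i$ in patch $j$, the data depend on $(z_i,v_j)$ only through $z_iv_j$, which is independent of $z_i$. Given the data, these $H$ labels are therefore independent and uniform. The success probability is at most $\E2^{-H}\to0$.

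\smallskip\noindent{\bf Case 3: $\delta=c_2\dd$.}
Here $\sigma>0$. Put $\lambda=\delta/\sigma$. Since $\delta$ dominates the other two terms, we have $\lambda^2\ge\log n$ and $nh^q\to\infty$. Moreover,
\begin{equation}\label{eq:snr}
\lambda^4nh^q\le C\sigma^{-4}n\min\{\delta^{4+q/\beta},\delta^4\}\le Cc_2^4\,p'\log n .
\end{equation}

\emph{The posterior.} Let $X_i^0$ be coordinate $q+2$ of $X_i$, and let $X_i'$ consist of its last $p'$ coordinates. Integrating out the $v_j$ shows that the posterior of $z$ is proportional to
\[
\prod_i\exp\Big\{\frac{\delta}{\sigma^2}z_iX_i^0\Big(1-\sum_j\phi_j(u_i)\Big)\Big\}\ \prod_jf\Big(\frac{\delta}{\sigma^2}\Big\|\sum_i\phi_j(u_i)z_iX_i'\Big\|\Big).
\]
Here $f(t)=\E\cosh(tv_{11})$, with $v_{11}$ the first coordinate of $v_1$, is strictly increasing on $[0,\infty)$.

For the true labels, put $\zeta_i=z_iX_i'/\sigma$. If $u_i$ is in core $j$, then flipping $z_i$ leaves the first product unchanged. The flip strictly increases the posterior exactly when
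\[
\Delta_i:=\Big\langle\zeta_i,\ \sum_{l\ne i}\phi_j(u_l)\zeta_l\Big\rangle<0 .
\]
The posterior mode maximizes the success probability. So it suffices to show that, with probability $1-o(1)$, some core point has $\Delta_i<0$.

\emph{Pairing.} Call a patch \emph{typical} if its core contains at least $cnh^q\ge3$ points and the patch contains at most $Cnh^q$ points. Each patch is typical with probability $1-o(1)$. By Markov's inequality, at least half of them are typical with probability $1-o(1)$. Condition on such $(u_i)$, and on $z$ and $(v_j)$. The vectors $\zeta_l$ are now independent, and $\zeta_l\sim N(\lambda\phi_j(u_l)v_j,I_{p'})$ in patch $j$.

Group the points of each typical core into disjoint pairs, leaving out at most one point. This gives at least $c'n$ pairs. For a pair $(i,i')$ in core $j$, write
\[
\zeta_i=\bar\zeta+g/\sqrt2,\qquad\zeta_{i'}=\bar\zeta-g/\sqrt2,\qquad R=\sum_{l\ne i,i'}\phi_j(u_l)\zeta_l .
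\]
Let $\mathcal F$ be generated by all pair means $\bar\zeta$ and all unpaired $\zeta_l$. The vectors $g$ of the different pairs are independent standard Gaussians, independent of $\mathcal F$. Paired points have weight one, so $R$ is $\mathcal F$-measurable. We have
\begin{equation}\label{eq:Delta}
\Delta_i=\bar\Delta-\frac{\|g\|^2-(p'-1)}2+\frac{\langle g,R\rangle}{\sqrt2},\qquad\bar\Delta:=\|\bar\zeta\|^2-\frac{p'-1}2+\langle\bar\zeta,R\rangle .
\end{equation}
Thus the events $\{\Delta_i<0\}$, one for each pair, are independent given $\mathcal F$.

\emph{One pair.} Let $M=\sum_{l\ne i,i'}\phi_j(u_l)^2$, so that $1\le M\le Cnh^q$. By \eqref{eq:snr}, we can choose $c_2$ so that $\lambda^4M\le p'\log n/64$. In particular $\log n\le\lambda^2M\le p'$. The vectors $\bar\zeta\sim N(\lambda v_j,I/2)$ and $R\sim N(\lambda Mv_j,MI)$ are independent. Hence
\begin{gather*}
\E\bar\Delta=\lambda^2+\tfrac12+\lambda^2M\le3\lambda^2M\le\tfrac38\sqrt{Mp'\log n},\\
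\Var\bar\Delta\le2\big(2\lambda^2+\tfrac12p'\big)+2\big(\lambda^2M+\tfrac12\lambda^2M^2+\tfrac12Mp'\big)\le9Mp' .
\end{gather*}
Also, $\|R\|^2/M$ stochastically dominates $\chi^2_{p'}$. By Chebyshev's inequality, the $\mathcal F$-measurable event
\begin{equation}\label{eq:goodpair}
\bar\Delta\le\tfrac12\sqrt{Mp'\log n},\qquad\|R\|^2\ge Mp'/2
\end{equation}
has probability at least $1-C/\log n$.

On this event, write $g=tR/\|R\|+g^\perp$ with $g^\perp\perp R$. By \eqref{eq:Delta}, we have $\Delta_i<0$ whenever $t<-\sqrt{\log n}$ and $\|g^\perp\|^2\ge p'-1$. Given $\mathcal F$, these two events are independent. Their probabilities are $n^{-1/2+o(1)}$ and, since $p'\to\infty$, $1/2+o(1)$. So $\Prob(\Delta_i<0\mid\mathcal F)\ge n^{-2/3}$ on \eqref{eq:goodpair}, for large $n$.

By Markov's inequality, at least half of the pairs satisfy \eqref{eq:goodpair} with probability $1-o(1)$. The conditional probability that none of them has $\Delta_i<0$ is then at most $\exp(-c'n^{1/3}/2)\to0$. \qed

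\subsection{Proof of Corollary~\ref{cor:dist}}

Let $\delta=\max\{\dn/2,c\,\ds,c\,\dd\}$, with $c$ from Theorem~\ref{thm:lower}, and consider a model in $\Theta(\delta)\subset\Theta(0)$. By assumption, $\delta$ is at least a large multiple of $(\log n/n)^{1/q}$. By \eqref{eq:mass} and a union bound over a net, the latent points of each cluster are $\delta/8$-dense in their submanifold with probability $1-o(1)$, uniformly over the class.

Suppose in addition that $\tilde d$ has uniform error at most $\delta/4$. Join $i$ and $j$ when $\tilde d_{ij}\le\delta/2$. No edge joins two clusters, and all pairs at latent distance at most $\delta/4$ are joined. So the connected components are the sets $G_k^*$. Theorem~\ref{thm:lower} now gives the claim. \qed

\subsection{Proof of Lemma~\ref{lem:latent}}\label{sec:latent}

We take $\gamma<1/(4N_0\sqrt q)$ small enough for the proofs of (b) and (c). Then we choose $c_0$, and finally $C_0$ and $A_0$.

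(a) Take a $\gamma r/2$-net of $\cM_k$. It has at most $C(\gamma h)^{-q}=O(n)$ points. By \eqref{eq:mass}, the expected number of $j\in I_{\ell,q_k}$ with $z_j=k$ and $Y_j$ within $\gamma r/2$ of a given net point is at least $2c_0m$, for a structural $c_0$. By Chernoff's bound, this number is below $c_0m$ with probability at most $e^{-c_0m/4}$.

(b) Condition on $(z_j,Y_j)$, with $j$ clear. The ball $B(Y_j,3\gamma r)$ meets only submanifolds of dimension at least $s$. The expected number of other points of $I_{\ell,s}$ in it is therefore at most $2mr^{-s}C(3\gamma r)^s\le m/8$. There are $m$ or more of them with probability at most $(e/8)^m\le e^{-m}$.

For large $A_0$, a union bound gives (a) and (b) with the stated probability. The other two parts follow deterministically from (a).

(c) Let $s=q_k$. By \eqref{eq:chart}, $\Phi_y(r\,\cC_s)\subset B(y,r/\sqrt2)$. The parts of the submanifolds of dimension less than $s$ that lie in $B(y,r)$ are covered by $C\gamma^{1-s}$ balls of radius $\gamma r$. Consider the set of $u\in\cC_s$ for which $\Phi_y(ru)$ is within $4\gamma r$ of such a submanifold. By \eqref{eq:chart}, it is covered by $C\gamma^{1-s}$ sets of diameter at most $10\gamma$. So its volume is at most $C\gamma$.

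For small $\gamma$, the cube concentric with $\kappa$ and of half its side contains a point $u$ outside this set. Apply (a) at $\Phi_y(ru)$. The resulting indices are clear. Their parameters are within $\gamma$ of $u$, hence in the interior of $\kappa$.

(d) By (c), we can form $\lceil c_0m\rceil$ disjoint families of clear indices, each with one index for every grid cube. Consider one family, with points $Y_j=\Phi_y(ru_j)$. By Lemma~\ref{lem:remez}, $|f(0)|\le C\max_j|f(u_j)|$ for all polynomials $f$ of degree at most $\beta-1$. By the Hahn--Banach theorem, there are weights with $\sum_j|w_j|\le C$ such that $f(0)=\sum_jw_jf(u_j)$ for all such $f$.

Apply this to the coordinates of $u\mapsto\Psi_y(ru)$. Then \eqref{eq:chart} gives $\|y-\sum_jw_jY_j\|\le C\Lambda r^\beta$. Now average the weight vectors of all the families. The error bound is preserved. Since the supports are disjoint, the average has Euclidean norm at most $C/\sqrt{c_0m}$. \qed

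\subsection{Proof of Lemma~\ref{lem:train}}

Condition on all $(z_i,Y_i)$, and fix $\ell$, $a$ and $b$. Let $\theta\in(0,1)$ be a constant to be chosen. For each $k$, take a maximal $(\theta r_\ell/\Lambda)$-separated subset of $\cM_k\cap(\cR_a\cup\cR_b)$. By the packing bounds, these sets have at most $C(\theta r_*)^{-q}$ points in total, also when $\ell=0$.

The coefficient vectors of the polynomials $\Psi_y$ at these points span a space of dimension at most a constant $D_0=D_0(\theta,r_*,q,\beta,\Lambda)$. Enlarge it to dimension $D=\min(p,D_0)$, and let $P$ be its projector. By \eqref{eq:chart},
\begin{equation}\label{eq:width}
\|P^\perp y\|\le\Lambda(\theta r_\ell/\Lambda)^\beta\le\theta\eps_\ell\qquad(y\in\cR_a\cup\cR_b).
\end{equation}
Both $P$ and $\bar\cS_a\cup\bar\cS_b$ depend only on the latent variables. So the rows of $\Xi$ are independent $N(0,\Sigma)$ vectors. By \eqref{eq:size}, there are at most $\bar m=2C'm$ of them.

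Let $R=(\vX-\Xi)P^\perp$, so that $\|R\|\le\sqrt{\bar m}\,\theta\eps_\ell$. Let $\nu_0=\tr(P^\perp\Sigma P^\perp)$ and $E_0=\vX P^\perp\vX^\top-\nu_0I$. For a fixed unit vector $w$,
\[
w^\top E_0w=\|R^\top w\|^2+2\langle R^\top w,g\rangle+(\|g\|^2-\nu_0),\qquad g=P^\perp\Xi^\top w\sim N(0,P^\perp\Sigma P^\perp).
\]
Apply the Gaussian tail bound and \eqref{eq:g2} with $x=4\bar m$. With probability at least $1-4e^{-4\bar m}$,
\[
|w^\top E_0w|\le C\bar m(\theta^2\eps_\ell^2+\sigma^2)+C\sigma^2\sqrt{p\bar m}.
\]
The unit sphere has a $1/4$-net of at most $9^{\bar m}$ points, and $\|E_0\|$ is at most twice the maximum of $|w^\top E_0w|$ over this net. Using \eqref{eq:basic}, we obtain with probability at least $1-4e^{-\bar m}$ that
\[
\frac{\|E_0\|}{\tau}\le CC'\Big(\theta^2+\frac1{\eta^2\log n}+\frac1{\sqrt{\log n}}\Big).
\]
Next use \eqref{eq:g3}, \eqref{eq:g1} and \eqref{eq:width}, with $n$ so large that $D\le\bar m$. With probability at least $1-(n+1)e^{-\bar m}$, for all $Y_i\in\cR_a\cup\cR_b$,
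\[
\|\Xi P\|\le4\sigma\sqrt{\bar m},\qquad\|\vX P^\perp Y_i\|\le\sqrt{\bar m}\,(\theta\eps_\ell+3\sigma)\,\theta\eps_\ell .
\]
The constant $C'$ does not depend on $\theta$, and $\sigma\le\eps_\ell/(\eta\sqrt{\log n})$. Choosing $\theta$ small and then $n_0$ large gives \eqref{eq:train1} and \eqref{eq:train2}. There are at most $n^2$ triples $(\ell,a,b)$, and $n^2(n+5)e^{-\bar m}\le n^{-2}$. \qed

\subsection{Proof of Lemma~\ref{lem:test}}\label{sec:test}

By induction, $d_\ell(i,j)$ is a function of $X_i$, $X_j$ and the data indexed by $I_0\cup\dots\cup I_\ell$. Hence the anchors and the matrices $W_{ab}$ of level $\ell$ depend only on the data indexed outside $T_\ell$. Condition on these data and on all latent variables. For fixed $a,b$, the vectors $W_{ab}\xi_i$ with $i\in T_\ell$ are then independent centered Gaussians in $\bR^D$, with covariance at most $\sigma^2\|W_{ab}\|^2I$.

For (a), apply \eqref{eq:g1} with $x=5\log n$ to each of at most $n^3$ triples $(a,b,i)$.

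For (b), note that the separation of the anchors is determined by the conditioning at level $L$. When it holds, the packing bounds show that each $Y_i$ lies in $\cR_a$ for at most $C$ anchors. Apply \eqref{eq:g1} with $x=(1+\alpha/4)\log n$ to these at most $Cn$ pairs $(a,i)$. For large $n$ we have $\sqrt D+\sqrt{2x}\le(1+\alpha/4)\sqrt{2\log n}$, which gives the first claim.

By Markov's inequality, each $j\in\bar\Omega_a$ is counted in the second claim with probability at most $D/\sqrt{\log n}$. By independence and \eqref{eq:size}, the count reaches $c_0m/2$ with probability at most
\[
2^{C'm}\big(D/\sqrt{\log n}\big)^{c_0m/2}\le e^{-m}
\]
for large $n$. A union bound over the anchors completes the proof. \qed

\appendix

\section{Proof of the approximate isometry}

\begin{proof}[Proof of Lemma~\ref{lem:pca}]
Put $\vA=\vX P$. Then $\vX\vX^\top=\vA\vA^\top+\nu_0I+E_0$ with $\|E_0\|=\zeta$. The matrix $\vA\vA^\top$ has rank at most $D$, so it is singular, and Weyl's inequality gives $|\nu-\nu_0|\le\zeta$. Therefore
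\[
\vG:=\vX\vX^\top-\nu I=\vA\vA^\top+E,\qquad\|E\|\le2\zeta\le\tau .
\]
In particular $\lambda_{D+1}\le\tau$. Hence $W^\top W=\vX^\top H\vX$, where $H=\sum_{\lambda_j>\tau}\lambda_j^{-1}e_je_j^\top$ has norm at most $1/\tau$. Also, $WW^\top$ is diagonal, with nonzero entries $1+\nu/\lambda_j$. This proves \eqref{eq:Wnorm}.

Let $\Pi=I-H\vG$ be the spectral projector of $\vG$ for the interval $[0,\tau]$. Substituting $\vA\vA^\top=\vG-E$ gives
\[
\|\vA^\top H^{1/2}\|^2\le2,\qquad\|\vA^\top H\|^2\le2/\tau,\qquad\|\vA^\top\Pi\|^2\le2\tau .
\]
Consider $\vB=PW^\top WP=\vA^\top H\vA$ as an operator on $V$. The first bound gives $0\preceq\vB\preceq2I$, so $\|I-\vB\|\le1$. For any $w$,
\[
(I-\vB)\vA^\top w=\vA^\top w-\vA^\top H(\vG-E)w=\vA^\top\Pi w+\vA^\top HEw .
\]
By the other two bounds, this vector has norm at most $2\sqrt{2\tau}\,\|w\|$. So for $y\in V$,
\[
\|(I-\vB)y\|\le\sqrt{8\tau}\,\|w\|+\|y-\vA^\top w\| .
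\]
The polar decomposition of $W|_V:V\to\bR^D$ provides an isometry $U:\bR^D\to V$ with $UWy=\vB^{1/2}y$ for $y\in V$. Since $|1-\sqrt x|\le|1-x|$ for $x\ge0$, we have $\|(I-\vB^{1/2})y\|\le\|(I-\vB)y\|$. This proves \eqref{eq:iso}.
\end{proof}

\section{Proofs on polynomial sheets}

\begin{proof}[Proof of Lemma~\ref{lem:remez}]
Normalize so that $\sup_{\cC_s}|f|=1$. Such polynomials form a compact set. There is $c>0$ such that, for each of them, the set $\{|f|\le c\}$ occupies less than a fraction $1/\Lambda$ of $\cC_s$. Otherwise a limit of such polynomials would vanish on a set of positive volume, which is impossible.

These polynomials are also uniformly Lipschitz. For large $N_0$ and all $s\le q$, they oscillate by at most $c/2$ on each grid cube. If $\max_\kappa|f(u_\kappa)|\le c/2$, then $|f|\le c$ on at least $N_0^s/\Lambda$ grid cubes, a contradiction. So the lemma holds with $C=2/c$.
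\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
If $t\ge h$, the diameter bound gives the claim with $C=5$. Let $t<h$. Since $K\le\Lambda$, there is a $k$ such that at least $N_0^s/\Lambda$ grid cubes $\kappa$ contain a point $u_\kappa$ with $\|\Gamma(u_\kappa)-y_\kappa\|\le t$ for some $y_\kappa\in\cM_k$. Let $y$ be one of the points $y_\kappa$. The ball $B(y,6h)$ contains the image of $\Gamma$ and all the $y_\kappa$. Using the parametrization of $\cM_k$ at $y$, define
\[
g(x)=x-\Psi_y\big(O_y^\top(x-y)\big).
\]
For $\|u\|\le6h$, the derivative of $\Psi_y$ at $u$ has norm at most $1+\Lambda(e^{6h}-1)\le3$. So $g$ is $4$-Lipschitz on $B(y,6h)$.

Every $y'\in\cM_k\cap B(y,6h)$ equals $\Phi_y(O_y^\top(y'-y))$. Hence \eqref{eq:chart} gives
\[
\|g(y_\kappa)\|\le\Lambda(6h)^\beta,\qquad\dist(x,\cM_k)\le\|g(x)\|+\Lambda(6h)^\beta\quad(x\in B(y,6h)).
\]
The first inequality and the Lipschitz bound yield $\|g(\Gamma(u_\kappa))\|\le(4+6^\beta\Lambda)t$. For each unit vector $e\in\bR^p$, the function $\langle e,g\circ\Gamma\rangle$ is a polynomial of degree at most $\beta^2$. Applying Lemma~\ref{lem:remez} to all these polynomials gives $\sup_{\cC_s}\|g\circ\Gamma\|\le Ct$. The second inequality completes the proof.
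\end{proof}

\end{document}
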